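\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\1}{\mathbf 1}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\trv}{\underline{\operatorname{Tr}}\,}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\loc}{{\rm loc}}
\newcommand{\eF}{\epsilon_{\rm F}}
\newcommand{\norm}[1]{\left\|#1\right\|}

\title{Screening and thermodynamic limit for disordered crystals\\ with Coulomb interaction}
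\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the reduced Hartree-Fock model of a disordered crystal with the Coulomb interaction, at zero temperature and in dimension $d\le3$. The nuclear charge is an arbitrary stationary ergodic positive measure of finite intensity, so that point nuclei are allowed. We prove that the self-consistent equation has a stationary solution, that its density and electric field are unique, and that it is the almost sure thermodynamic limit of the supercell model. When the energy per unit volume is finite, the solutions are exactly the ground states of the model of Canc\`es, Lahbabi and Lewin, who obtained the equation and the limit for Yukawa interactions. The main tool is a screening estimate: the mean-field potential never exceeds the Fermi level by more than a universal constant.
\end{abstract}

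\tableofcontents

\section{Introduction}

The nuclear charge of an alloy or of a glass fluctuates on all length scales. Since the Coulomb kernel decays slowly, the potential of these fluctuations need not be finite, even after the average charge has been subtracted. The existence of a mean-field Hamiltonian then depends on the electrons compensating the fluctuations very accurately. This compensation is called \emph{screening}.

Screening is well understood in theories of Thomas-Fermi type, where the density solves a local elliptic equation. There, the potential can be bounded for very general arrangements of nuclei \cite{Brezis,CLBL98}, and the thermodynamic limit of random crystals has been identified \cite{BLBL}. For the many-body Schr\"odinger equation the limit is known to exist for some random crystals \cite{BlLe}, but it has no explicit description. The reduced Hartree-Fock (rHF) model lies between the two. Its electrons are quantum, and their density is a nonlocal function of the potential. Perfect crystals and local defects were treated in \cite{CLBL01,CDL}.

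Canc\`es, Lahbabi and Lewin \cite{CLL} introduced the rHF model for stationary nuclear densities. They proved that a ground state exists, and has a unique density, whenever some state has finite energy. For the short-range Yukawa interaction they also derived the self-consistent equation and showed that the model is the limit of the supercell model. In the Coulomb case they left three questions open: the existence of a mean-field potential, the thermodynamic limit, and a bound on the supercell potential uniform in the size of the box \cite[Sections 4.4 and 5]{CLL}. Later work dealt with short-range interactions \cite{Lahbabi}, with periodic insulators \cite{GL}, or with small perturbations of jellium at positive temperature \cite{CZ}. To our knowledge the three questions have remained open. The purpose of this article is to answer them.

\medskip

We work in dimension $d\in\{1,2,3\}$ and write $c=|S^{d-1}|$ and $Q=[-1/2,1/2)^d$. The nuclear charge is a random Radon measure $\mu\ge0$, stationary under an ergodic action of $\Z^d$. Our standing assumption is
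\begin{equation}\label{eq:hyp}
0<\bar\mu:=\EE\,\mu(Q)<\infty .
\end{equation}
There is no smallness, regularity, mixing or spectral gap condition. If $V$ is the mean-field potential and $\eF$ the Fermi level, the self-consistent equation for the density matrix $\gamma$ and the function $\phi=\eF-V$ is
\begin{equation}\label{eq:SCF}
\begin{cases}
\gamma=\1_{(-\infty,0)}(H)+\delta,\qquad 0\le\delta\le\1_{\{0\}}(H),\qquad H=-\frac12\Delta-\phi,\\[1mm]
-\Delta\phi=c\,(\mu-\rho_\gamma).
\end{cases}
\end{equation}

In Section~\ref{sec:local} we show that solutions to \eqref{eq:SCF} minimize the energy locally, and we use this to compare two of them. Section~\ref{sec:screening} contains the screening estimates. Theorem~\ref{th:universal} says that, on any torus and for any nonzero nuclear charge,
\begin{equation}\label{eq:universal}
\phi\ge-C_0\qquad\text{and}\qquad\rho_\gamma\le C\,(1+\phi_+)^{d/2}
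\end{equation}
pointwise, with constants depending only on $d$. The first inequality bounds the work function of the solid. The second is one half of the Thomas-Fermi relation. The uniform bound asked for in \cite{CLL} follows in dimensions two and three (Theorem~\ref{th:screening}).

Estimates similar to \eqref{eq:universal} were proved in Thomas-Fermi-von Weizs\"acker theory by Benguria and Lieb \cite{BL} and by Solovej \cite{So90}. We take from them the idea of applying the maximum principle to a combination of $\phi$ and the density. That theory has a local nonlinear term which is absent here, and we replace it by the Lieb-Thirring inequality at a suitably chosen point and scale. For a single atom, a universal bound on the ionization energy is due to Solovej \cite{So91} in rHF theory. A recent preprint \cite{OAI} gives one for the many-body atom, together with a bound on the excess charge of molecules. These results concern finite systems, and we do not use them.

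In Section~\ref{sec:stationary} we prove that \eqref{eq:SCF} has a stationary solution under \eqref{eq:hyp}, and that $\rho_\gamma$ and $\nabla\phi$ are unique (Theorem~\ref{th:existence}). When the energy is finite, the solutions are the Coulomb ground states of \cite{CLL} (Theorem~\ref{th:min}). In Section~\ref{sec:limit} we show that, almost surely, the supercell energy per unit volume converges to the ground state energy, finite or not, and that the electric field converges in the bulk at the rate $1/L$ in quadratic mean (Theorem~\ref{th:limit}). The renormalized energy of point nuclei is treated in Proposition~\ref{prop:point}.

One question is settled only in part. We prove that $\delta=0$, so that $\gamma$ itself is unique, when $d=1$ or when $\mu$ is a bounded function. For singular or unbounded charges in dimensions two and three we do not exclude an eigenvalue at the Fermi level.

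\section{Local properties of electronic states}\label{sec:local}

\subsection{Basic definitions}

We set $T=-\frac12\Delta$ and
\[
p=1+\frac2d,\qquad q=1+\frac d2\le\frac52,\qquad \alpha=\min\Big(1,\frac d2\Big).
\]
Constants $C$ depend only on $d$, unless a subscript shows otherwise. We write $\Gamma_L=LQ$ and $\T_L=\R^d/L\Z^d$ for $L\ge1$ an integer. Functions and measures on $\T_L$ are identified with periodic ones on $\R^d$.

Let $X$ be $\R^d$ or a torus. A \emph{state} is an operator $0\le\sigma\le1$ on $L^2(X)$ whose density and kinetic energy density,
\[
\rho_\sigma=\sum_i|u_i|^2,\qquad t_\sigma=\frac12\sum_i|\nabla u_i|^2,
\]
are locally integrable. Here $u_i=\sigma^{1/2}f_i$ for an orthonormal basis $(f_i)$. By the Cauchy-Schwarz inequality, $|\nabla\sqrt{\rho_\sigma}|^2\le2t_\sigma$.

A \emph{cut-off} is a function $\chi\in C_c^\infty(\R^d,[0,1])$. Whenever a torus $\T_L$ is involved, we require its support to lie in an open cube of side $L$. The operator $\chi\sigma\chi$ can then be regarded as acting on any of the spaces considered. The Lieb-Thirring inequality \cite{LT} gives, with $K=K(d)>0$,
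\begin{equation}\label{eq:LT}
K\int(\chi^2\rho_\sigma)^p\le\tr(T\chi\sigma\chi)=\int\chi^2t_\sigma-\frac12\int\chi\Delta\chi\,\rho_\sigma .
\end{equation}
In particular $\rho_\sigma\in L^p_\loc\subset H^{-1}_\loc$.

We denote by $\Pi_\lambda$ the free Fermi gas of density $\lambda$ on $\R^d$, for which $t_{\Pi_\lambda}=C\lambda^p$. The next construction is due to Lewin, Lieb and Seiringer \cite{LLS}.

\begin{lemma}[States with a given density]\label{lem:LLS}
Let $0\le\varrho\in L^p_\loc(\R^d)$ with $\sqrt\varrho\in H^1_\loc$. There is a state $\sigma[\varrho]$ with density $\varrho$, acting on $L^2(\{\varrho>0\})$, such that $t_{\sigma[\varrho]}\le C(\varrho^p+|\nabla\sqrt\varrho|^2)$.
\end{lemma}

\begin{proof}
Fix a real $g\in C_c^\infty(1,2)$ with $\int g^2=1$. Let $g_\lambda=g(\lambda/\varrho)$, which is $0$ where $\varrho=0$, and set $\sigma[\varrho]=\int_0^\infty g_\lambda\Pi_\lambda g_\lambda\,d\lambda/\lambda$. This operator is at most $\int g(s)^2ds/s\le1$. Its density is $\int g_\lambda^2\,d\lambda=\varrho$, and its kinetic energy density is $\int(C\lambda^{2/d}g_\lambda^2+\frac12|\nabla g_\lambda|^2)\,d\lambda$. The substitution $\lambda=s\varrho$ gives the bound.
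\end{proof}

\subsection{Solutions and the supercell model}

\begin{definition}[Solutions]
Let $\mu\ge0$ be a Radon measure on $X$. A \emph{solution} is a pair $(\gamma,\phi)$, with $\gamma$ a state and $\phi\in L^{5/2}_\loc(X)$ real, such that $H=T-\phi$ is essentially self-adjoint on $C_c^\infty(X)$ and \eqref{eq:SCF} holds.
\end{definition}

The first line of \eqref{eq:SCF} is equivalent to $\1_{(-\infty,0)}(H)\le\gamma\le\1_{(-\infty,0]}(H)$. The exponent $5/2$ is no restriction, because the Coulomb kernel $Y_0$ (which solves $-\Delta Y_0=c\delta_0$) belongs to $L^s_\loc$ for all $s<3$. By elliptic regularity, if $v\in L^2$ and $(T-\phi)v\in L^2$, then $v\in H^2_\loc$.

On $\T_L$, let $D_L(f,f)=c\langle f,(-\Delta)^{-1}f\rangle$, with the zero Fourier mode omitted, and let $U=c(-\Delta)^{-1}\mu\in L^{5/2}(\T_L)$. The \emph{supercell model} consists in minimizing
\begin{equation}\label{eq:supercell}
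\tr\big((T-U)\gamma\big)+\tfrac12D_L(\rho_\gamma,\rho_\gamma)\qquad\text{under the constraint }\tr\gamma=\mu(\T_L).
\end{equation}
We recall the standard facts about this problem (see \cite{CLBL01,CDL}). It has a minimizer, since $U$ is infinitesimally $T$-bounded and $T$ has compact resolvent. The functional is convex, and strictly convex in $\rho_\gamma$. The minimizers therefore share the same density and the same potential $V=c(-\Delta)^{-1}(\rho_\gamma-\mu)$. They are the states for which $(\gamma,\eF-V)$ is a solution for some $\eF\in\R$. Conversely, every solution on $\T_L$ is neutral and minimizes \eqref{eq:supercell}.

\subsection{Local minimality}

We write $\tr(H\chi\sigma\chi)$ for $\tr(T\chi\sigma\chi)-\int\chi^2\phi\rho_\sigma$, which is finite by \eqref{eq:LT}.

\begin{lemma}[Local minimality]\label{lem:min}
Let $(\gamma,\phi)$ be a solution, $\chi$ a cut-off and $\sigma$ a state. For $\epsilon>0$, let $P^+_\epsilon=\1_{[\epsilon,\infty)}(H)$ and $P^-_\epsilon=\1_{(-\infty,-\epsilon]}(H)$. Then
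\begin{multline}\label{eq:M}
\tr(H\chi\sigma\chi)-\tr(H\chi\gamma\chi)+\frac12\int|\nabla\chi|^2\rho_\gamma\\
\ge\epsilon\tr\big(P^+_\epsilon\chi\sigma\chi\big)+\epsilon\tr\big(P^-_\epsilon\chi(1-\sigma)\chi\big)\ge0 .
\end{multline}
\end{lemma}

\begin{proof}
For $v\in H^2_\loc$ we have the localization formula
\begin{equation}\label{eq:IMS}
\operatorname{Re}\langle\chi^2v,Hv\rangle=\langle\chi v,H\chi v\rangle-\tfrac12\norm{v\nabla\chi}_2^2 .
\end{equation}
Let $\gamma_n=\gamma\1_{[-n,\infty)}(H)$. We apply \eqref{eq:IMS} to the functions $\gamma_n^{1/2}f_i\in D(H)$, sum over $i$ and let $n\to\infty$. Since $H\gamma_n=-H_-\1_{[-n,0)}(H)$, monotone convergence gives
\begin{equation}\label{eq:Hminus}
\|H_-^{1/2}\chi\|_{\rm HS}^2=-\tr(H\chi\gamma\chi)+\frac12\int|\nabla\chi|^2\rho_\gamma<\infty .
\end{equation}
For smooth $v$, the spectral theorem gives $\langle\chi v,H\chi v\rangle\ge\epsilon\|P_\epsilon^+\chi v\|^2-\|H_-^{1/2}\chi v\|^2$. By \eqref{eq:Hminus} this extends to $v\in H^1_\loc$. Summing over $v=\sigma^{1/2}f_i$ and adding \eqref{eq:Hminus}, we bound the left side of \eqref{eq:M} from below by
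\[
\epsilon\tr(P^+_\epsilon\chi\sigma\chi)+\tr\big(H_-^{1/2}\chi(1-\sigma)\chi H_-^{1/2}\big).
\]
It remains to use $H_-\ge\epsilon P_\epsilon^-$.
\end{proof}

Taking $\sigma=0$, and then using \eqref{eq:LT} and Young's inequality, we obtain
\begin{align}
\tr(T\chi\gamma\chi)&\le\int\Big(\chi^2\phi+\frac12|\nabla\chi|^2\Big)\rho_\gamma,\label{eq:kin1}\\
\tr(T\chi\gamma\chi)&\le C\int_{\supp\chi}\phi_+^q+\int|\nabla\chi|^2\rho_\gamma .\label{eq:kin2}
\end{align}

\subsection{Two comparison principles}\label{sec:comparison}

In this subsection the cut-off is $\chi=\zeta(\cdot/R)^7$, with $\zeta\in C_c^\infty(\R^d,[0,1])$ and $R>0$. Errors are measured by
\[
\mathcal R(f,\varrho)=R^{d-2}\bigg\{\Big(R^{-d}\int_{\supp\chi}|f|^{1/2}\Big)^4+R^{-d}\int_{\supp\chi}\varrho\bigg\}.
\]
For every $\epsilon>0$ and every $f$ which is $H^1$ near $\supp\chi$,
\begin{equation}\label{eq:interp}
\int|\nabla\chi|^2f^2\le\epsilon\int\chi^2|\nabla f|^2+C_{\epsilon,\zeta}\,\mathcal R(f,0).
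\end{equation}
By scaling it is enough to check this for $R=1$. Then $|\nabla\chi|^2f^2\le C_\zeta|\chi f|^{12/7}|f|^{2/7}$. By H\"older's inequality, the left side of \eqref{eq:interp} is at most $C_\zeta\norm{\chi f}_4^{12/7}(\int_{\supp\chi}|f|^{1/2})^{4/7}$. We conclude with the Sobolev inequality $\norm{\chi f}_4\le C_\zeta\norm{\nabla(\chi f)}_2$ and Young's inequality.

\begin{proposition}[Stability of the electric field]\label{prop:stab}
Let $(\gamma_1,\phi_1)$ and $(\gamma_2,\phi_2)$ be solutions, possibly on different spaces, whose nuclear charges agree near $\supp\chi$. Then $\psi=\phi_1-\phi_2$ satisfies
\[
\int\chi^2|\nabla\psi|^2+\int|\nabla\chi|^2\psi^2\le C_\zeta\,\mathcal R(\psi,\rho_{\gamma_1}+\rho_{\gamma_2}).
\]
\end{proposition}

\begin{proof}
Near $\supp\chi$ we have $\Delta\psi=c(\rho_{\gamma_1}-\rho_{\gamma_2})$, so $\psi$ is $H^1$ there. We write \eqref{eq:M} for each solution with the other state as $\sigma$, and add. The kinetic terms cancel, and we are left with
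\[
\int|\nabla(\chi\psi)|^2-\int|\nabla\chi|^2\psi^2=-c\int\chi^2\psi\,(\rho_{\gamma_1}-\rho_{\gamma_2})\le\frac c2\int|\nabla\chi|^2(\rho_{\gamma_1}+\rho_{\gamma_2}).
\]
Hence $\int\chi^2|\nabla\psi|^2\le\int|\nabla\chi|^2(4\psi^2+c\rho_{\gamma_1}+c\rho_{\gamma_2})$. Now use \eqref{eq:interp} with $\epsilon=1/8$.
\end{proof}

To a state $\sigma$ and a vector field $F$ we associate the energy density
\[
e(\sigma,F)=t_\sigma+\frac{|F|^2}{2c}.
\]

\begin{proposition}[Comparison of energies]\label{prop:energy}
Let $(\gamma,\phi)$ be a solution, $\sigma$ a state, $b\ge0$, and $F$ a vector field. Assume that, near $\supp\chi$, $F$ is square integrable and one of the following holds:
\begin{itemize}
\item[(a)] $\dv F=c(\mu-\rho_\sigma)$ and $b=0$;
\item[(b)] $\dv F\ge c(\mu-\rho_\sigma)$ and $\phi+b\ge0$.
\end{itemize}
Then, for all $0<\epsilon<1$,
\[
(1-\epsilon)\int\chi^2e(\gamma,\nabla\phi)\le\int\chi^2\big(e(\sigma,F)+b\rho_\sigma\big)+C_{\epsilon,\zeta}\,\mathcal R(\phi+b,\rho_\gamma+\rho_\sigma).
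\]
\end{proposition}

\begin{proof}
Near $\supp\chi$, the positive measure $\mu$ is dominated by an element of $H^{-1}$. It thus belongs to $H^{-1}$, and $\phi$ is $H^1$ there. Let $\Psi=\phi+b$ and $G=F+\nabla\phi$. Completing a square, we find
\[
\frac{\chi^2}2\big(|F|^2-|\nabla\phi|^2\big)=\frac{\chi^2}2|G|^2-\chi^2G\cdot\nabla\Psi\ge-G\cdot\nabla(\chi^2\Psi)-2|\nabla\chi|^2\Psi^2 .
\]
We have $\dv G=c(\rho_\gamma-\rho_\sigma)$ in case (a), and $\dv G\ge c(\rho_\gamma-\rho_\sigma)$ with $\Psi\ge0$ in case (b). In both cases,
\[
\frac1{2c}\int\chi^2\big(|F|^2-|\nabla\phi|^2\big)\ge\int\chi^2\Psi(\rho_\gamma-\rho_\sigma)-\frac2c\int|\nabla\chi|^2\Psi^2 .
\]
On the other hand, \eqref{eq:M} and the identity in \eqref{eq:LT} give
\begin{equation}\label{eq:M2}
\int\chi^2(t_\sigma-t_\gamma)\ge\int\chi^2\phi(\rho_\sigma-\rho_\gamma)-C_\zeta\,\mathcal R(0,\rho_\gamma+\rho_\sigma).
\end{equation}
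We add these inequalities, drop the term $b\int\chi^2\rho_\gamma\ge0$, and apply \eqref{eq:interp} to $\Psi$.
\end{proof}

\section{Screening estimates}\label{sec:screening}

\subsection{A universal bound}

\begin{theorem}[Universal screening estimate]\label{th:universal}
There are constants $C_0$ and $C$, depending only on $d\in\{1,2,3\}$, such that every solution on a torus with $\mu\neq0$ satisfies
\[
\boxed{\ \sqrt{\rho_\gamma}\le\phi+C_0,\qquad\rho_\gamma\le C(1+\phi_+)^{d/2}.\ }
\]
\end{theorem}

The idea is as follows. If $\phi$ were very negative somewhere, the maximum principle would produce a point where $\sqrt{\rho_\gamma}$ is large and comparable to $\phi-\inf\phi$. The Pauli principle only allows a density of order $(\phi-\inf\phi)^{d/2}$, and $d/2<2$.

We use three classical facts.
\begin{itemize}
\item \emph{Kato's inequality} \cite[Lemma A.1]{Brezis}: if $f,g\in L^1_\loc$ and $\Delta f\ge g$, then $\Delta f_+\ge g\1_{\{f>0\}}$.
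\item \emph{The strong maximum principle} \cite[Chapter 9]{LL}: if $v\ge0$ and $\Delta v\le Cv$ near a point, and the averages of $v$ on small balls around this point tend to $0$, then $v$ vanishes near it.
\item \emph{The weak Harnack inequality} \cite[Theorem 8.18]{GT}: if $f\ge0$ is superharmonic in $B_{8s}$ and $d\le3$, then $\norm f_{L^2(B_{4s})}\le Cs^{d/2}\operatorname{ess\,inf}_{B_{2s}}f$.
\end{itemize}

\begin{proof}
Since $H$ has compact resolvent, $\gamma=\sum_i|u_i\rangle\langle u_i|$ is a finite sum, where $u_i\in H^2(\T_L)$ and $Hu_i=E_iu_i$ with $E_i\le0$. The function $u=\sqrt{\rho_\gamma}$ is therefore continuous, and $u\not\equiv0$ by neutrality. Letting $\epsilon\to0$ in $\Delta(\epsilon+\sum_i|u_i|^2)^{1/2}$ gives the inequality of M.~and T.~Hoffmann-Ostenhof \cite{HO},
\begin{equation}\label{eq:sub}
-\Delta u\le2\phi u .
\end{equation}
The function $\phi$ is locally the sum of a continuous function and a superharmonic one. We choose the lower semicontinuous representative, with values in $(-\infty,+\infty]$, which is everywhere the limit of its averages on small balls. Set
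\[
b=\max(u-\phi),\qquad\Psi=\phi+b_+ .
\]
Then $\Psi\ge u$, $\Psi\ge\phi$, and, since $\mu\ge0$,
\begin{equation}\label{eq:super}
\Delta\Psi\le cu^2\le c\Psi^2\qquad\text{on }\R^d .
\end{equation}

\paragraph{Step 1.} \emph{If $b>0$, there is a point $x_*$ with $\Psi(x_*)=u(x_*)\ge2b/(2+c)$.}
The function $v=\Psi-u\ge0$ is lower semicontinuous, so its zero set is closed. This set is not empty, by the definition of $b$. By \eqref{eq:sub} and \eqref{eq:super},
\[
\Delta v\le cu^2+2\phi u=2uv+u\big((2+c)u-2b\big).
\]
Suppose that $(2+c)u<2b$ on the zero set of $v$. Then $\Delta v\le2\norm u_\infty v$ near this set, which is thus open by the strong maximum principle. Hence $v\equiv0$. The displayed inequality now forces $u\equiv0$, a contradiction.

\paragraph{Step 2.} \emph{Let $\kappa=2/c$. If $\Psi\ge\kappa s^{-2}$ a.e.\ on $B_{2s}(y)$, then $\Psi(x)\ge\kappa\max(s,|x-y|)^{-2}$ for all $x$.}
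This is a comparison with a solution of Sommerfeld type, as in \cite{LS}. The function $g=\kappa|x-y|^{-2}$ satisfies $\Delta g=(8-2d)\kappa|x-y|^{-4}\ge cg^2$ away from $y$. By \eqref{eq:super} and Kato's inequality, $(g-\Psi)_+$ is subharmonic for $|x-y|>s$. It vanishes for $s<|x-y|<2s$ and tends to $0$ at infinity. Its extension by $0$ is then a nonnegative subharmonic function on $\R^d$ tending to $0$, hence it is zero. Averaging on small balls gives the claim at every point.

\paragraph{Step 3.} \emph{We have $u^2\le C(1+\Psi)^{d/2}$ everywhere.}
Fix $x_0$ with $u(x_0)>0$ and $\Psi(x_0)<\infty$, and let
\[
R=\min\Big(\tfrac14,\sqrt{\kappa/(2\Psi(x_0))}\Big).
\]
Since $\Psi(x_0)<\kappa R^{-2}$, Step 2 shows that
\begin{equation}\label{eq:inf}
\operatorname*{ess\,inf}_{B_{2s}(y)}\Psi<\kappa s^{-2}\qquad\text{for all }y\in B_R(x_0)\text{ and }0<s\le R .
\end{equation}
We select a point near which $u$ is almost maximal, a standard device in blow-up arguments (see \cite{PQS}). Let $y$ maximize $(R-|x-x_0|)^{d/2}u(x)$ on $\overline{B_R(x_0)}$, and set
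\[
A=u(y),\qquad r=\tfrac12(R-|y-x_0|)>0,\qquad s=\min(r/8,A^{-1/2}).
\]
In the rest of this step all balls are centered at $y$. On $B_r\supset B_{8s}$ we have $u\le2^{d/2}A\le3A\le3s^{-2}$. By \eqref{eq:super}, the function
\[
\Psi+\frac{9c}{2d}\,s^{-4}\big(64s^2-|x-y|^2\big)
\]
is nonnegative and superharmonic in $B_{8s}$. The weak Harnack inequality and \eqref{eq:inf} give
\begin{equation}\label{eq:harnack}
\norm\Psi_{L^2(B_{4s})}\le Cs^{d/2-2}.
\end{equation}
By \eqref{eq:sub}, $-\Delta u\le6A\Psi$ in $B_{8s}$. The Green function is locally square integrable, so for $0<\theta\le1$,
\[
A\le\frac1{|B_{\theta s}|}\int_{B_{\theta s}}u+CA(\theta s)^{2-d/2}\norm\Psi_{L^2(B_{\theta s})}\le\frac1{|B_{\theta s}|}\int_{B_{\theta s}}u+CA\theta^{2-d/2}.
\]
We fix $\theta$, depending only on $d$, so that the average of $u$ on $B_{\theta s}$ is at least $A/2$. Take a cut-off $\chi$ supported in $B_{2s}$, with $\chi=1$ on $B_s$ and $|\nabla\chi|\le C/s$. By Jensen's inequality, \eqref{eq:LT}, \eqref{eq:kin1} and \eqref{eq:harnack},
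\[
K|B_{\theta s}|(A/2)^{2p}\le K\int(\chi u)^{2p}\le9A^2\int_{B_{2s}}(\Psi+Cs^{-2})\le CA^2s^{d-2}.
\]
Since $2p-2=4/d$, this says that $A^2s^d\le C$. If $s=r/8$, we get $A^2r^d\le C$. If $s=A^{-1/2}$, we get $A^{2-d/2}\le C$, hence $A\le C$ and again $A^2r^d\le C$. By the choice of $y$, we conclude that $R^du(x_0)^2\le(2r)^dA^2\le C$, which is the claim.

\paragraph{Step 4.} \emph{Conclusion.}
If $b>0$, Steps 1 and 3 give $u(x_*)^2\le C(1+u(x_*))^{d/2}$. As $d<4$, this bounds $u(x_*)$, and therefore $b\le C_0$. This is the first inequality of the theorem. The second follows from Step 3, since $\Psi\le\phi+C_0$.
\end{proof}

\subsection{Local bounds on the potential}

An upper bound on $\phi$ must depend on the nuclei. It comes from the fact that a deep potential well attracts many electrons.

\begin{proposition}[Local bounds]\label{prop:local}
Let $(\gamma,\phi)$ be a solution with $\phi\ge-C_0$. For all $k\in\Z^d$,
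\begin{equation}\label{eq:local}
\norm\phi_{L^{5/2}(Q+k)}^\alpha\le C\big(1+(\rho_\gamma+\mu)(3Q+k)\big).
\end{equation}
If $d\ge2$ and $(\rho_\gamma+\mu)(B_R)$ grows at most polynomially, then, with $\epsilon_0=\epsilon_0(d)>0$,
\begin{equation}\label{eq:weighted}
\norm\phi_{L^{5/2}(Q+k)}+\int_{Q+k}\rho_\gamma\le CM_k,\qquad M_k:=1+\int e^{-\epsilon_0|x-k|}\,d\mu(x).
\end{equation}
\end{proposition}

\begin{proof}
Fix $y\in Q+k$. We center all balls at $y$ and put $N=1+(\rho_\gamma+\mu)(B_1)$. In $B_1$ we write $\phi=g+h$, where $g=Y_0*(\1_{B_1}(\mu-\rho_\gamma))$ and $h$ is harmonic. Then $\norm g_{L^{5/2}(B_1)}\le CN$. Since $h\ge-C_0-g$, the mean value property gives $h\ge-CN$ on $B_{1/2}$. By Harnack's inequality, $|h|\le C(h(y)_++N)$ on $B_{1/4}$. It remains to bound $h(y)$, which we may assume positive.

Let $\chi$ be a fixed nonzero radial cut-off supported in $B_{1/4}$, and $a=\int\chi^2$. For $\lambda\ge1$, the mean value property and \eqref{eq:LT} give
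\begin{align*}
\tr(H\chi\Pi_\lambda\chi)&\le C\lambda^p-a\lambda h(y)+C\lambda N,\\
\tr(H\chi\gamma\chi)&\ge-C\int_{B_1}|g|^q-\int\chi^2h\rho_\gamma\ge-CN^q-C(h(y)+N)N .
\end{align*}
Thus \eqref{eq:M} yields $a\lambda h(y)\le C(\lambda^p+\lambda N+N^q+N^2)+C_1Nh(y)$. With the choice $\lambda=(1+2C_1/a)N^{\max(1,d/2)}$, we obtain $h(y)\le CN^{1/\alpha}$. Covering $Q+k$ by finitely many balls of radius $1/4$ proves \eqref{eq:local}.

If $d\ge2$, then $\alpha=1$. For $\epsilon\le1$, the weight $w=\exp(-\epsilon\sqrt{1+|x-k|^2})$ satisfies $|\Delta w|\le C\epsilon w$. By Poisson's equation and \eqref{eq:local},
\[
\int w\rho_\gamma=\int w\,d\mu+\frac1c\int\phi\Delta w\le\int w\,d\mu+C\epsilon\Big(\int w\,(1+\rho_\gamma)+\int w\,d\mu\Big).
\]
All these integrals are finite. For $\epsilon=\epsilon_0$ small enough we get $\int w\rho_\gamma\le CM_k$, and \eqref{eq:weighted} follows from \eqref{eq:local}.
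\end{proof}

From now on $\mu$ is random, stationary and ergodic, and satisfies \eqref{eq:hyp}. Let $\mu_L$ be the $L$-periodic measure equal to $\mu$ on $\Gamma_L$. We denote by $(\gamma_L,\phi_L)$ any solution on $\T_L$ with charge $\mu_L$, taking $\phi_L=0$ if $\mu_L=0$. We write $\phi_L=\eF^L-V_L$, where $V_L$ has mean zero.

\begin{theorem}[Uniform bounds for the supercell]\label{th:screening}
For all $L$ and all realizations of $\mu$,
\begin{equation}\label{eq:average}
\sum_{k\in\Gamma_L\cap\Z^d}\norm{\phi_L}^\alpha_{L^{5/2}(Q+k)}\le C\big(L^d+\mu(\Gamma_L)\big).
\end{equation}
If $d\ge2$, then $-C_0\le\eF^L\le C(1+L^{-d}\mu(\Gamma_L))$ and
\[
\sup_{L,k}\ \EE\norm{V_L}_{L^{5/2}(Q+k)}\le C(1+\bar\mu).
\]
If in addition $\mu(Q)\le M$ a.s., then $\sup_{L,k}\norm{V_L}_{L^{5/2}(Q+k)}\le C(1+M)$ a.s.
\end{theorem}

\begin{proof}
Theorem~\ref{th:universal} allows us to apply Proposition~\ref{prop:local}. Summing \eqref{eq:local} and using neutrality gives \eqref{eq:average}. This also bounds $\eF^L$, which is the mean of $\phi_L$. The other bounds follow from \eqref{eq:weighted}, because $\EE\,\mu_L(Q+j)=\bar\mu$ for all $j$.
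\end{proof}

\section{Stationary reduced Hartree-Fock model}\label{sec:stationary}

As in \cite{CLL}, $L^r_s$ and $H^1_s$ are the spaces of stationary functions, with norms computed on $\Omega\times Q$. An operator is \emph{ergodic} if it is covariant under the translations of $\Z^d$, and $\trv A=\EE\tr(\1_QA\1_Q)$. We use the ergodic theorem in the following form. If $f\ge0$ is stationary, then almost surely, for all nonzero $0\le g\in C_c(\R^d)$,
\begin{equation}\label{eq:ergodic}
\lim_{R\to\infty}R^{-d}\int g(x/R)f(x)\,dx=\Big(\int g\Big)\,\EE\int_Qf\in[0,\infty].
\end{equation}
The same holds for stationary measures.

\subsection{Self-consistent field equation}

A \emph{stationary solution} is a random pair $(\gamma,\phi)$ which is almost surely a solution on $\R^d$, such that $\gamma$ is ergodic, $\phi$ is stationary, and $\rho_\gamma$ and $|\phi|^{1/2}$ belong to $L^1_s$.

\begin{theorem}[Existence and uniqueness]\label{th:existence}
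Let $d\le3$ and assume \eqref{eq:hyp}.
\begin{itemize}
\item[(i)] There exists a stationary solution $(\gamma,\phi)$. It can be chosen so that \eqref{eq:universal} holds and
\[
\trv\gamma=\bar\mu,\qquad\EE\norm\phi^\alpha_{L^{5/2}(Q)}\le C(1+\bar\mu).
\]
\item[(ii)] If $(\gamma',\phi')$ is another stationary solution, then $\rho_{\gamma'}=\rho_\gamma$ and $\phi'-\phi$ is a deterministic constant. If this constant is not zero, then $\gamma'=\gamma$.
\item[(iii)] If $d=1$, or if $\mu\in L^\infty(\Omega\times\R^d)$, then $\gamma'=\gamma=\1_{(-\infty,0)}(H)$.
\end{itemize}
\end{theorem}

Under \eqref{eq:hyp} alone, $H$ need not be bounded below, and the criterion for self-adjointness used in \cite{CLL} asks for more moments than we have. We use the following one, which is proved in the Appendix. Let $\mathcal N(\phi)$ be the number of negative Dirichlet eigenvalues of $T-\phi$ in $(-1,1)^d$.

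\begin{lemma}[Essential self-adjointness]\label{lem:sa}
Let $\phi\in L^{5/2}_\loc(\R^d)$ be a real random function, stationary under a measure-preserving action of $\Z^d$. If $\EE\,\mathcal N(\phi)<\infty$, then $T-\phi$ is almost surely essentially self-adjoint on $C_c^\infty(\R^d)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{th:existence}]
We begin with uniqueness. We then construct a solution on a larger probability space, in the spirit of the metastates of Aizenman and Wehr \cite{AW}, and use uniqueness to bring it back to $\Omega$.

\paragraph{Step 1.} \emph{Uniqueness.}
Consider two stationary solutions for the same $\mu$, on a probability space where the action need not be ergodic, and let $\psi=\phi'-\phi$. By Birkhoff's theorem, the error in Proposition~\ref{prop:stab} is almost surely $O(R^{d-2})$. The spatial averages of the bounded variable $\min(1,\int_Q|\nabla\psi|^2)$ thus tend to $0$, so its expectation vanishes. Hence $\nabla\psi=0$, and $\rho_{\gamma'}=\rho_\gamma$ by Poisson's equation. If $\psi$ is a constant $a>0$, then
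\begin{equation}\label{eq:order}
\gamma\le\1_{(-\infty,0]}(H)\le\1_{(-\infty,a)}(H)\le\gamma'.
\end{equation}
The nonnegative operator $\gamma'-\gamma$ has zero density, so it is zero. The case $a<0$ is symmetric. For an ergodic action, $\psi$ is deterministic. This proves (ii).

\paragraph{Step 2.} \emph{Limit in law of the supercell solutions.}
Let $\mathcal X$ be the Polish space of triples $(\mu,\phi,\gamma)$. It carries the vague topology for $\mu\ge0$, the strong topology of $L^{5/2}_\loc$ for $\phi$, and the weak operator topology for $0\le\gamma\le1$. The group $\Z^d$ acts on $\mathcal X$ by translation.

Let $\Lambda_L=\Gamma_{L-\sqrt L}\cap\Z^d$. We fix one realization of $\mu$ such that $L^{-d}\mu(\Gamma_L)\to\bar\mu$, and such that the empirical measure of its translates by $\Lambda_L$ converges weakly to the law of $\mu$. Almost every realization has these properties. We regard $\gamma_L$ as an operator on $L^2(\Gamma_L)$, extended by zero. Let $\QQ_L$ be the empirical measure of the translates of $(\mu,\phi_L,\gamma_L)$ by $\Lambda_L$.

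By \eqref{eq:average} and neutrality, for each $j\in\Z^d$ and all large $L$,
\[
\int\Big(\norm\phi^\alpha_{L^{5/2}(Q+j)}+|\Delta\phi|(Q+j)\Big)\,d\QQ_L\le C(1+\bar\mu).
\]
A set of functions on which these quantities are bounded for each $j$ is relatively compact in $L^{5/2}_\loc$. Indeed, it is bounded in $W^{1,r}_\loc$ for all $r<3/2$. Hence $(\QQ_L)$ is tight. Let $\QQ$ be a limit point. It is translation invariant, and its first marginal is the law of $\mu$.

The cubes $(-1,1)^d+k$, $k\in\Lambda_L$, split into $2^d$ families of disjoint cubes. By the min-max principle, the total number of negative Dirichlet eigenvalues in one family is at most the number of negative eigenvalues of $T-\phi_L$ on $\T_L$. The latter is at most $\tr\gamma_L=\mu(\Gamma_L)$. The functions $\mathcal N(\phi)$, $\tr(\1_Q\gamma\1_Q)$ and $\norm\phi_{L^{5/2}(Q)}$ are lower semicontinuous on $\mathcal X$. Therefore
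\begin{equation}\label{eq:Qbounds}
\int\Big(\mathcal N(\phi)+\tr(\1_Q\gamma\1_Q)+\norm\phi^\alpha_{L^{5/2}(Q)}\Big)\,d\QQ\le C(1+\bar\mu).
\end{equation}
By Lemma~\ref{lem:sa}, $H=T-\phi$ is essentially self-adjoint $\QQ$-almost surely.

\paragraph{Step 3.} \emph{For $\QQ$-almost every triple, $(\gamma,\phi)$ is a solution with charge $\mu$ and satisfies \eqref{eq:universal}.}
A point $(\mu,\phi,\gamma)$ of the support of $\QQ$ is a limit of triples $(\mu^n,\phi^n,\gamma^n)$, where $(\gamma^n,\phi^n)$ is a supercell solution in a box $\Gamma^n$ and the boxes exhaust $\R^d$. By Poisson's equation, $\rho_{\gamma^n}$ is bounded in $L^1_\loc$. By \eqref{eq:kin2}, $\tr(T\chi\gamma^n\chi)$ is then bounded for each cut-off $\chi$. Hence $\gamma$ is a state. Since the Dirichlet Laplacian on a ball has compact resolvent, $\tr(\chi\gamma^n\chi)\to\tr(\chi\gamma\chi)$. Together with \eqref{eq:LT}, this shows that $\rho_{\gamma^n}\rightharpoonup\rho_\gamma$ weakly in $L^p_\loc$. Poisson's equation and \eqref{eq:universal} thus pass to the limit.

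Let $H^n$ be the periodic mean-field operator on $L^2(\Gamma^n)$, extended by the identity on the orthogonal complement. For $f\in C_c^\infty$ we have $H^nf\to Hf$. When $C_c^\infty$ is a core for $H$, this implies strong resolvent convergence, so $g(H^n)\to g(H)$ strongly for all bounded continuous $g$. Suppose that $g_1\le\1_{(-\infty,0)}$ and $g_2\ge\1_{(-\infty,0]}$ are bounded and continuous. From $g_1(H^n)\le\gamma^n\le g_2(H^n)$ we get $g_1(H)\le\gamma\le g_2(H)$. Optimizing over $g_1$ and $g_2$ gives the first line of \eqref{eq:SCF}.

\paragraph{Step 4.} \emph{A solution depending only on $\mu$.}
Let $\QQ_\mu$ be the conditional law of $(\phi,\gamma)$ given $\mu$. It is covariant under translations, so two conditionally independent copies of $(\gamma,\phi)$ are jointly stationary. Step 1 applies to them, by \eqref{eq:Qbounds}. For almost every $\mu$, it follows that $\QQ_\mu$-almost surely
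\[
\rho_\gamma=\rho^\mu,\qquad\phi=\phi^\mu+a,\qquad a=\int_Q\phi,
\]
where $\rho^\mu$ and $\phi^\mu$ depend only on $\mu$. Let $\bar a$ be the smallest median of $a$ under $\QQ_\mu$, and set
\[
\bar\phi=\phi^\mu+\bar a,\qquad\bar\gamma=\int\gamma\,d\QQ_\mu .
\]
These are measurable and covariant functions of $\mu$, and $\bar\gamma$ has density $\rho^\mu$.

If $a$ is $\QQ_\mu$-almost surely constant, then $(\bar\gamma,\bar\phi)$ is a solution by convexity. Its local kinetic energy is finite by \eqref{eq:kin2}. Otherwise, \eqref{eq:order} shows that $\gamma=\bar\gamma$ almost surely. The set of all $a$ such that $(\bar\gamma,\phi^\mu+a)$ is a solution is then a closed interval of full $\QQ_\mu$-measure, and so it contains $\bar a$.

The bounds \eqref{eq:universal} are preserved when $a$ increases, and $\QQ_\mu(a\le\bar a)\ge1/2$. They therefore hold for $\bar\phi$. The convex function $a\mapsto\norm{\phi^\mu+a}_{L^{5/2}(Q)}$ is at least its value at $\bar a$ on one side of $\bar a$. Hence
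\[
\norm{\bar\phi}^\alpha_{L^{5/2}(Q)}\le2\int\norm\phi^\alpha_{L^{5/2}(Q)}\,d\QQ_\mu .
\]
Evaluating $(\bar\gamma,\bar\phi)$ at $\mu(\omega)$ gives a stationary solution on $\Omega$, which we now call $(\gamma,\phi)$.

By the ergodic theorem, $\int_{\Gamma_R}|\phi|=O(R^{d/\alpha})=o(R^{d+2})$ almost surely. Testing Poisson's equation against $\zeta(\cdot/R)$ and using \eqref{eq:ergodic}, we find $\trv\gamma=\bar\mu$. This proves (i).

\paragraph{Step 5.} \emph{Proof of (iii).}
By (ii), it is enough to show that $\trv\1_{\{0\}}(H)=0$. If $d=1$, the kernel of $H$ has dimension at most two, so its dimension per unit volume is zero. If $d\ge2$ and $\mu$ is bounded, then $\phi$ is uniformly locally integrable by \eqref{eq:weighted}. As $\phi\ge-C_0$ and $-\Delta\phi\le c\norm\mu_\infty$, the mean value inequality shows that $\phi$ is bounded. Bourgain and Klein \cite{BK} proved that, for a bounded ergodic potential in dimension $d\le3$, the measure $B\mapsto\trv\1_B(H)$ has no atom. This concludes the proof. The journal version of \cite{CLL} uses \cite{BK} in the same way in the Yukawa case.
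\end{proof}

\subsection{Ground states}

It is convenient to express the energy through the electric field, as is done for Coulomb gases \cite{SS}. We set
\begin{equation}\label{eq:I}
\boxed{\ I_\mu=\inf\Big\{\EE\int_Qe(\sigma,F)\ :\ \dv F=c(\mu-\rho_\sigma)\Big\}\in[0,\infty],\ }
\end{equation}
where $\sigma$ is an ergodic state with $\rho_\sigma\in L^1_s$, and $F$ is a stationary field in $L^2_s$.

For $\mu\in L^1_s$, the Coulomb problem of \cite{CLL} is to minimize $\frac12\trv(-\Delta\sigma)+\frac12D_0(f,f)$ over neutral states, with $f=\mu-\rho_\sigma$. Here $D_0=\lim_{m\to0}D_m$ and $D_m(f,f)=\norm{W_m*f}^2_{L^2_s}$. The kernel $W_m\in L^1(\R^d)$ acts on $L^2_s$ as $\sqrt c\,(m^2-\Delta_s)^{-1/2}$, where $\Delta_s$ is the stationary Laplacian. The next lemma shows that this problem has the same value and the same minimizing states as \eqref{eq:I}.

\begin{lemma}[Coulomb energy and electric field]
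Let $f\in L^1_s$. There is a field $F\in L^2_s$ with $\dv F=cf$ if and only if $\EE\int_Qf=0$ and $D_0(f,f)<\infty$. In this case $cD_0(f,f)$ is the minimum of $\norm F^2_{L^2_s}$ over such fields.
\end{lemma}

\begin{proof}
Given $F$, let $f_\epsilon$ and $F_\epsilon$ be mollifications in $x$. Then $\EE\int_Qf=\EE\int_Qf_\epsilon=0$, and
\[
cD_m(f_\epsilon,f_\epsilon)=\|(m^2-\Delta_s)^{-1/2}\dv F_\epsilon\|_{L^2_s}^2\le\norm F_{L^2_s}^2 .
\]
Since $W_m*f_\epsilon\to W_m*f$ in $L^1_s$, Fatou's lemma gives $cD_0(f,f)\le\norm F^2_{L^2_s}$. Conversely, $V_m=W_m*W_m*f\in H^1_s$ solves $(m^2-\Delta)V_m=cf$, and
\[
\norm{\nabla V_m}_{L^2_s}^2+m^2\norm{V_m}_{L^2_s}^2=cD_m(f,f)\le cD_0(f,f).
\]
Thus $m^2V_m\to0$, and any weak limit $F$ of $-\nabla V_m$ satisfies $\dv F=cf$ and $\norm F^2_{L^2_s}\le cD_0(f,f)$.
\end{proof}

\begin{theorem}[Ground states and stationary solutions]\label{th:min}
Every stationary solution $(\gamma,\phi)$ satisfies $\EE\int_Qe(\gamma,\nabla\phi)=I_\mu$. If $I_\mu<\infty$, the minimizers of \eqref{eq:I} are the pairs $(\sigma,-\nabla\phi)$ such that $(\sigma,\phi)$ is a stationary solution.
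\end{theorem}

For $\mu\in L^1_s$, the condition $I_\mu<\infty$ is exactly the one under which ground states are constructed in \cite[Theorem 4.2]{CLL}. All those ground states therefore solve \eqref{eq:SCF}.

\begin{proof}
The inequality $\EE\int_Qe(\gamma,\nabla\phi)\ge I_\mu$ holds by definition. Let $(\sigma,F)$ be admissible in \eqref{eq:I}. We apply Proposition~\ref{prop:energy}(a), divide by $R^d$, and let $R\to\infty$ and then $\epsilon\to0$. By \eqref{eq:ergodic}, we obtain $\EE\int_Qe(\gamma,\nabla\phi)\le\EE\int_Qe(\sigma,F)$. This proves the first statement. It also shows that every stationary solution gives a minimizer when $I_\mu<\infty$.

Now let $(\sigma,F)$ be a minimizer. The problem is convex, and strictly convex in $F$, so $F=-\nabla\phi$. Hence $\rho_\sigma=\rho_\gamma$ and $\EE\int_Q(t_\sigma-t_\gamma)=0$. Take $\chi=\zeta(\cdot/R)$ with $\zeta=1$ on $Q$. The left side of \eqref{eq:M} equals $\int\chi^2(t_\sigma-t_\gamma)+\frac12\int|\nabla\chi|^2\rho_\gamma$, whose expectation is $o(R^d)$. By covariance,
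\[
\sum_{k\in\Gamma_{R/2}\cap\Z^d}\EE\,\big\|P_\epsilon^+\chi(\cdot+k)\sigma^{1/2}\1_Q\big\|^2_{\rm HS}\le\EE\tr(P_\epsilon^+\chi\sigma\chi)=o(R^d).
\]
We can thus choose $k_R\in\Gamma_{R/2}$ so that the corresponding term tends to $0$. Since $\chi(\cdot+k_R)\to1$ strongly, Fatou's lemma gives $P_\epsilon^+\sigma^{1/2}\1_Q=0$. By covariance, $P^+_\epsilon\sigma=0$. In the same way, $P_\epsilon^-(1-\sigma)=0$. As $\epsilon>0$ is arbitrary, $\1_{(-\infty,0)}(H)\le\sigma\le\1_{(-\infty,0]}(H)$.
\end{proof}

\section{Thermodynamic limit in the Coulomb case}\label{sec:limit}

The ground state energy of the supercell, including the repulsion of the nuclei, is
\[
\boxed{\ I^L_\mu=\min_{\tr\sigma=\mu(\Gamma_L)}\Big\{\tr(T\sigma)+\frac12D_L(\rho_\sigma-\mu_L,\rho_\sigma-\mu_L)\Big\}=\int_{\Gamma_L}e(\gamma_L,\nabla\phi_L).\ }
\]
It is infinite when $\mu_L\notin H^{-1}(\T_L)$. In this section, $(\gamma,\phi)$ is the stationary solution of Theorem~\ref{th:existence}(i).

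\begin{theorem}[Thermodynamic limit]\label{th:limit}
Let $d\le3$ and assume \eqref{eq:hyp}. Almost surely, for every choice of the supercell solutions and every $0<\theta<1$,
\begin{equation}\label{eq:fieldlimit}
\frac1{L^d}\int_{\Gamma_{\theta L}}|\nabla\phi_L-\nabla\phi|^2=O(L^{-2}),
\end{equation}
and
\begin{equation}\label{eq:energylimit}
\lim_{L\to\infty}\frac{I^L_\mu}{L^d}=I_\mu\in[0,\infty].
\end{equation}
If $\mu\in L^r_s$, with $r=2$ for $d\ge2$ and $r=3$ for $d=1$, then $I_\mu<\infty$ and \eqref{eq:energylimit} also holds in $L^1(\Omega)$.
\end{theorem}

The constant in \eqref{eq:fieldlimit} depends on $\omega$ and $\theta$. Since $c(\rho_{\gamma_L}-\rho_\gamma)=\Delta(\phi_L-\phi)$ inside the box, this estimate also gives the convergence of the densities in an averaged $H^{-1}$ norm. For $d\ge2$, the condition $\mu\in L^2_s$ is the one assumed in \cite[Theorem 5.2]{CLL} for the Yukawa interaction. For $d=1$ a third moment is unavoidable in the last statement, because the kinetic energy of $Z$ electrons on a fixed circle grows like $Z^3$.

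\begin{proof}
We use the cut-offs of Section~\ref{sec:comparison} with $R=L$ and $\zeta$ fixed. By \eqref{eq:average}, neutrality and \eqref{eq:ergodic}, all the error terms $\mathcal R$ below are almost surely $O(L^{d-2})$.

\paragraph{Step 1.} \emph{Convergence of the field, and lower bound.}
Let $\zeta$ be supported in the interior of $Q$, with $\zeta=1$ on $\theta Q$. Then $\mu_L=\mu$ near $\supp\chi$, and Proposition~\ref{prop:stab} gives \eqref{eq:fieldlimit}. When $I_\mu^L<\infty$, we apply Proposition~\ref{prop:energy}(a) to the solution $(\gamma,\phi)$ and the pair $(\gamma_L,-\nabla\phi_L)$. With \eqref{eq:ergodic} and Theorem~\ref{th:min}, we obtain
\[
\liminf_{L\to\infty}L^{-d}I_\mu^L\ge(1-\epsilon)\,\theta^dI_\mu .
\]
Letting $\epsilon\to0$ and $\theta\to1$ proves the lower bound. In particular \eqref{eq:energylimit} holds if $I_\mu=\infty$.

\paragraph{Step 2.} \emph{Upper bound in the bulk.}
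Assume that $I_\mu<\infty$. Exchanging the roles of the two solutions in Step 1, we get
\begin{equation}\label{eq:bulk}
\limsup_{L\to\infty}L^{-d}\int_{\Gamma_{\theta L}}e(\gamma_L,\nabla\phi_L)\le I_\mu .
\end{equation}

\paragraph{Step 3.} \emph{The boundary layer.}
Near $\partial\Gamma_L$ the measure $\mu_L$ is glued from several pieces of $\mu$, and we use the lower bound $\phi_L\ge-C_0$. Put
\[
\varrho=\sum_{j\in\{-1,0,1\}^d}\rho_\gamma(\cdot+Lj),\qquad F=-\sum_{j\in\{-1,0,1\}^d}\nabla\phi(\cdot+Lj),\qquad\sigma=\sigma[\varrho].
\]
On $\Gamma_{3L}$ we have $\mu_L\le\sum_j\mu(\cdot+Lj)$, hence $\dv F\ge c(\mu_L-\rho_\sigma)$. By Lemma~\ref{lem:LLS},
\[
e(\sigma,F)+C_0\rho_\sigma\le C\sum_jf(\cdot+Lj),\qquad f:=\rho_\gamma+\rho_\gamma^p+e(\gamma,\nabla\phi).
\]
The function $f$ belongs to $L^1_s$, by Theorem~\ref{th:min} and \eqref{eq:LT}.

Choose finitely many functions $\zeta_i$, each supported in a cube of side less than $1$ contained in $2Q$, such that $\sum_i\zeta_i^{14}\ge1$ on $Q\setminus\theta Q$ and $\sum_i\int\zeta_i^{14}\le C(1-\theta)$. For each $\zeta_i$ we apply Proposition~\ref{prop:energy}(b) to $(\gamma_L,\phi_L)$, with $b=C_0$ and $\epsilon=1/2$. Summing over $i$ and using \eqref{eq:ergodic}, we find
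\[
\limsup_{L\to\infty}L^{-d}\int_{\Gamma_L\setminus\Gamma_{\theta L}}e(\gamma_L,\nabla\phi_L)\le C(1-\theta)\,\EE\int_Qf .
\]
We add \eqref{eq:bulk} and let $\theta\to1$. This proves \eqref{eq:energylimit}.

\paragraph{Step 4.} \emph{Convergence in $L^1(\Omega)$.}
Let $\eta$ be a radial probability density with $\sqrt\eta\in C_c^\infty(B_{1/2})$, and let $L\ge3$. We split $\Gamma_L$ into $2^d$ cubes of side $L/2$, and call $\mu^i$ the restrictions of $\mu$ to these cubes. The operator $\sigma=2^{-d}\sum_i\sigma[2^d\eta*\mu^i]$ defines a neutral state on $\T_L$, with density $\eta*\mu_L$.

Since $|\nabla\sqrt{\eta*\mu^i}|^2\le|\nabla\sqrt\eta|^2*\mu^i$, Lemma~\ref{lem:LLS} bounds its kinetic energy by $C\int_{\Gamma_L}(\mu+\mu^p)$. Since $|1-\int\eta(x)e^{-i\xi\cdot x}dx|\le|\xi|$, its Coulomb energy is at most $C\int_{\Gamma_L}\mu^2$. Hence
\[
0\le L^{-d}I_\mu^L\le CL^{-d}\int_{\Gamma_L}(1+\mu^r).
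\]
The right side converges in $L^1(\Omega)$. The left side is therefore uniformly integrable, and the last statement follows from \eqref{eq:energylimit}.
\end{proof}

Point nuclei have infinite self-energy when $d\ge2$, and for them \eqref{eq:energylimit} carries no information. We remove the self-energy in the usual way. With $\eta$ as in Step 4, the kernel $Y_0-Y_0*\eta$ has compact support, by Newton's theorem. We set
\[
W=(Y_0-Y_0*\eta)*\mu,\qquad\tilde e=t_\gamma-W\rho_\gamma+\frac1{2c}|\nabla(\phi-W)|^2 .
\]
We define $W_L$ and $\tilde e_L$ in the same way from $\mu_L$ and $(\gamma_L,\phi_L)$. The integral $\int_{\Gamma_L}\tilde e_L$ equals the minimum in \eqref{eq:supercell}, up to a term which depends only on the nuclei.

\begin{proposition}[Renormalized energy]\label{prop:point}
Let $d\in\{2,3\}$ and assume that $0<\EE\,\mu(Q)^{1+d/2}<\infty$. Then $\tilde e\in L^1_s$, and $L^{-d}\int_{\Gamma_L}\tilde e_L\to\EE\int_Q\tilde e$ almost surely.
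\end{proposition}

\begin{proof}
Let $f=\phi-W$, so that $-\Delta f=c(\eta*\mu-\rho_\gamma)$. The norms of $\phi$ and $W$ in $L^{5/2}(Q+k)$ are at most $CM_k$, by \eqref{eq:weighted}. Then \eqref{eq:kin2} and \eqref{eq:LT} give $\int_{Q+k}(t_\gamma+\rho_\gamma^p)\le CM_k^q$. Testing the equation for $f$ against $f$ times the square of a cut-off, and using H\"older's inequality, we obtain
\[
\int_{Q+k}\big(|\tilde e|+f^2+|\nabla f|^2\big)\le CM_k^q\le C\sum_{j\in\Z^d}e^{-\epsilon_0|j-k|}\big(1+\mu(Q+j)^q\big).
\]
In particular $\tilde e\in L^1_s$ and $f\in H^1_s$. The same bound holds for $\tilde e_L$, with $\mu_L$ in place of $\mu$. Summing over $k$ and using the ergodic theorem, we find
\[
\limsup_{L\to\infty}L^{-d}\int_{\Gamma_L\setminus\Gamma_{\theta L}}\big(|\tilde e_L|+|\tilde e|\big)\le C(1-\theta)\big(1+\EE\,\mu(Q)^q\big).
\]

It remains to treat the bulk. Let $\chi$ be as in Step 1 above, and let $\psi=\phi_L-\phi$. For $L$ large we have $W_L=W$ near $\supp\chi$, and $c(\rho_{\gamma_L}-\rho_\gamma)=\Delta\psi$ there. Hence
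\begin{align*}
\int\chi^2(\tilde e_L-\tilde e)={}&\int\chi^2\big(t_{\gamma_L}-t_\gamma-\phi(\rho_{\gamma_L}-\rho_\gamma)\big)\\
&-\frac1c\int\nabla(\chi^2f)\cdot\nabla\psi+\frac1{2c}\int\chi^2\big(|\nabla f+\nabla\psi|^2-|\nabla f|^2\big).
\end{align*}
By Proposition~\ref{prop:stab}, the second line is $O(L^{d-1})$. We apply \eqref{eq:M2} to each of the two solutions. This shows that the first term on the right lies between $-O(L^{d-2})$ and $c^{-1}\int\chi^2\psi\Delta\psi+O(L^{d-2})$. Finally, $\int\chi^2\psi\Delta\psi\le\int|\nabla\chi|^2\psi^2=O(L^{d-2})$. Thus $\int\chi^2(\tilde e_L-\tilde e)=o(L^d)$, and we conclude by letting $\theta\to1$.
\end{proof}

\section*{Appendix: Proof of Lemma~\ref{lem:sa}}
\addcontentsline{toc}{section}{Appendix: Proof of Lemma~\ref{lem:sa}}

We show that the deficiency spaces have dimension zero per unit volume. A related dimension argument is used for adjacency operators of unimodular random graphs \cite{Bordenave}.

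Let $H_0$ be the closure of $T-\phi$ on $C_c^\infty(\R^d)$. For $\operatorname{Im}z>0$, let $P_z$ be the orthogonal projection on $\ker(H_0^*-z)$. It is covariant. It is also measurable, since $1-P_z$ projects on the closed span of countably many vectors $(H_0-\bar z)f$. As $H_0$ is real, it is enough to prove that $P_z=0$ for one $z$.

We identify $L^2(\R^d)$ with $\ell^2(\Z^d,L^2(Q))$. If $S=(S_{jk})$ is a bounded covariant operator between two spaces of the form $\ell^2(\Z^d,\mathcal H)$, stationarity gives
\[
\trv S^*S=\sum_j\EE\norm{S_{j0}}_{\rm HS}^2=\sum_j\EE\norm{S_{0,-j}}^2_{\rm HS}=\trv SS^* .
\]
Let $P$ and $P'$ be covariant projections. Applying this identity to the partial isometry in the polar decomposition of $AP$, we obtain the following principle.
\begin{quote}
$(*)$ If a bounded covariant operator $A$ maps $\operatorname{Ran}P$ injectively into $\operatorname{Ran}P'$, then $\trv P\le\trv P'$.
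\end{quote}

\paragraph{Step 1.} \emph{The number $\trv P_z$ does not depend on $z$.}
Let $|z-z'|<\operatorname{Im}z'$, and let $v\in\operatorname{Ran}P_z$ satisfy $P_{z'}v=0$. Then $v=(H_0-\bar z')f$ for some $f\in D(H_0)$ with $\norm f\le\norm v/\operatorname{Im}z'$. Moreover,
\[
0=\langle v,(H_0-\bar z)f\rangle=\norm v^2+(\bar z'-\bar z)\langle v,f\rangle,
\]
so that $v=0$. By $(*)$, $\trv P_z\le\trv P_{z'}$. Exchanging $z$ and $z'$ shows that $\trv P_z$ is locally constant, hence constant.

\paragraph{Step 2.} \emph{This number is zero.}
Choose cut-offs $\chi_k=\chi_0(\cdot-k)$, supported in $(-1,1)^d+k$, with $\sum_k\chi_k^2=1$. For $E>0$, let $\pi_k$ be the spectral projection on $(-\infty,-E)$ of the Dirichlet operator $T-\phi$ in $(-1,1)^d+k$. The operator $Av=(\pi_k\chi_kv)_{k\in\Z^d}$ is bounded and covariant.

Suppose that $v\in\operatorname{Ran}P_z$ and $Av=0$. Then $v\in H^2_\loc$, and \eqref{eq:IMS} gives
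\[
-E\norm{\chi_kv}^2\le\langle\chi_kv,(T-\phi)\chi_kv\rangle=\operatorname{Re}z\,\norm{\chi_kv}^2+\tfrac12\norm{v\nabla\chi_k}^2 .
\]
Summing over $k$, we get $(-E-\operatorname{Re}z)\norm v^2\le C\norm v^2$. Thus $A$ is injective on $\operatorname{Ran}P_z$ when $\operatorname{Re}z<-E-C$. By $(*)$ and Step 1, $\trv P_z\le\EE\operatorname{rank}\pi_0$ for all $z$ and all $E>0$.

The rank of $\pi_0$ is at most $\mathcal N(\phi)$. It vanishes for $E$ large, because the Dirichlet operator is bounded below. By dominated convergence, $\trv P_z=0$. Hence $P_z=0$ almost surely.\qed

\end{document}
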